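# Hinges, simplicial volume, and linear volume growth for random closed geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complement of a generic closed geodesic, in the unit tangent bundle of any finite-area hyperbolic surface, has volume comparable to the length of the geodesic. The main step is an inequality for pseudo-Anosov flows. It also shows that a 3-manifold with a veering triangulation containing $h$ hinge tetrahedra has volume at least $v_3h/4$.

## 1. Introduction

Write $\mathrm{Vol}(M)=v_3\|M\|$, where $\|M\|$ is simplicial volume relative to the torus boundary and $v_3$ is the volume of the regular ideal tetrahedron. This is the hyperbolic volume when $M$ is hyperbolic. It is multiplicative in finite covers and subadditive under gluing along tori, and it does not increase under Dehn filling [Gr].

Let $\Sigma$ be an orientable hyperbolic surface or orbifold of finite area. A primitive oriented closed geodesic $\gamma$ is a knot in $T^1\Sigma$, with hyperbolic complement if $\gamma$ fills [FH]. Bergeron, Pinsky and Silberman [BPS] proved that every finite set $C$ of closed geodesics, of total length $\ell(C)$, satisfies
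$$\mathrm{Vol}(T^1\Sigma\setminus C)\le c_\Sigma\,\ell(C).\tag{1}$$
Cremaschi, Krifka, Martínez-Granado and Vargas Pallete [CKMV] raise the problem of a lower bound in terms of length, possibly linear, for generic geodesics.

**Previous results.** Rodríguez-Migueles gave a lower bound that counts arcs in pairs of pants [RM1], and constructed special sequences with volume of order $\ell/\log\ell$ [RM2]. The best generic bound I know is that of [CKMV]. It applies to closed surfaces glued without twists from isometric pairs of pants, and gives volume at least $\ell^{\alpha}$ for every $\alpha<\delta/2$. Here $\delta<1$ is the dimension of the limit set of the pants.

We obtain the exact order of growth on every $\Sigma$.

**Theorem A.** *There is an absolute constant $c>0$ with the following property. For every $\Sigma$, the proportion of primitive oriented closed geodesics $\gamma$ of length at most $L$ that satisfy*
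$$\mathrm{Vol}(T^1\Sigma\setminus\gamma)\ge c\,\ell(\gamma)$$
*tends to $1$ as $L\to\infty$.*

The same holds, with constant $c/2$, in the projective tangent bundle of a surface, which is the setting of [CKMV]. Indeed, the complement there is doubly covered by $T^1\Sigma\setminus(\gamma\cup\gamma^{-1})$.

The proof settles a second problem. A tetrahedron of a veering triangulation [Ag2] is a *hinge*, or *toggle*, if its two edges of angle $\pi$ have different colours. For once-punctured torus bundles, the volume is at least $v_3$ times the number of hinges [GF]. For other fibres, Brock's volume estimates [Br] have constants that depend on the fibre. Worden [Wo] records the general belief that the volume per hinge is bounded below independently of the fibre, and supports it with experiments. We prove this, with no fibering hypothesis.

**Theorem B.** *If $M$ has a finite veering triangulation with $h$ hinges, then $\mathrm{Vol}(M)\ge v_3h/4$.*

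The figure-eight knot complement has $h=2$ and volume $2v_3$, so the constant is within a factor $4$ of optimal.

Theorem A follows from a deterministic inequality. Let $\mu$ be the Liouville probability measure on $T^1\Sigma$, and let $\mathcal N_r$ denote the $r$-neighbourhood in the Sasaki metric.

**Theorem C.** *There are absolute constants $c_1,c_2,r_0>0$ with the following property. If $C$ is a finite set of closed geodesics, $0<r\le r_0$, and $\mu(\mathcal N_r(C))\ge\theta>0$, then*
$$\mathrm{Vol}(T^1\Sigma\setminus C)\ \ge\ \mathrm{Area}(\Sigma)\left(\frac{c_1\theta}{r^2\log(4/\theta)}-c_2\right).$$

Let $C_d$ be the set of closed geodesics of discriminant $d$ on the modular surface $\Sigma_{\rm mod}$. Experiments suggest that the volume of its complement is linear in its length [BrPS], and [CKMV] ask for a lower bound. We determine the exponent, though not the linear asymptotic.

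**Corollary D.** *As $d\to\infty$ through positive non-square discriminants,*
$$\mathrm{Vol}(T^1\Sigma_{\rm mod}\setminus C_d)=d^{1/2+o(1)}=\ell(C_d)^{1+o(1)}.$$

Modular links are Lorenz links [Gh]. Birman and Kofman [BK] group the overcrossing strands of a Lorenz braid into $k$ maximal packets of parallel strands. This gives a vector $\langle r_1^{s_1},\dots,r_k^{s_k}\rangle$ with $r_1<\dots<r_k$, and each packet becomes one twist syllable of a T-braid.

**Theorem E.** *If the Lorenz braid of a modular link $C$ has $k$ packets, then $\mathrm{Vol}(T^1\Sigma_{\rm mod}\setminus C)\ge v_3(k-1)/8$.*

The general lower bound of Hui, Ibarra and Rodríguez-Migueles [HIR] is linear in the number of distinct exponents in the code words. That number is $O(\sqrt n)$ for words with $n$ letters, whereas $k$ can be linear in $n$.

In [BK], parallel strands are absorbed into twists, and twisting keeps the volume bounded. Theorem E complements this by showing that each break between packets forces volume.

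**The method.** Alternations among the lifts of closed geodesics produce hinges (§4), and hinges are counted by a bounded 3-cocycle (§3).

The combinatorics draws on lower bounds for binary search trees. These are Wilber's alternation and funnel bounds [Wi], their comparison by Lecomte and Weinstein [LW], whose "z-rectangles" are our hinges, and the independent rectangle method [DSW, DHIKP]. Bounding simplicial volume by examining how leaves separate the vertices of a simplex is in the spirit of Agol [Ag1].

## 2. Hinges of a flow

Let $Y$ be a closed oriented 3-manifold with a transitive pseudo-Anosov flow. Anosov flows are allowed. The orbit space $\mathcal O$ of the lifted flow on $\widetilde Y$ is an oriented plane [FM]. It carries the stable and unstable foliations, which we call *vertical* and *horizontal*. We use two standard facts:

- A vertical leaf and a horizontal leaf meet at most once.
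- Each leaf contains at most one point with nontrivial stabiliser in $\pi_1Y$, that is, at most one lift of a closed orbit.

Let $C$ be a finite nonempty set of closed orbits containing all the singular orbits. Its lifts form a closed discrete set $\widetilde C\subset\mathcal O$.

A *rectangle* is an embedded product of two compact intervals, with coordinates $(x,y)$, whose vertical and horizontal segments lie in vertical and horizontal leaves. Coordinates are taken to preserve orientation. A rectangle is *$C$-maximal* if its interior misses $\widetilde C$ and each side has a point of $\widetilde C$ in its interior. We call these points its *vertices* $W,S,N,E$, by compass direction. A $C$-maximal rectangle is a *hinge* if
$$\big(y(E)-y(W)\big)\big(x(N)-x(S)\big)<0 .$$
Let $h(C)$ be the number of $\pi_1Y$-orbits of hinges.

The action on rectangles is free. If an element preserves a rectangle, its square fixes two corners on one leaf and is therefore trivial, and $\pi_1Y$ is torsion-free.

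**Theorem 2.1.** $\|Y\setminus C\|\ge h(C)/4$.

We use the following results on the Agol–Guéritaud construction.

**(V1)** $C$ is contained in a finite set $C'$ of closed orbits relative to which the flow has no perfect fits [Ts1, §2].

**(V2)** For such a set $C'$, the manifold $Y\setminus C'$ has a finite veering triangulation $\mathcal V$ with the following properties [LMT, §4; Ts1, §2].

- Its tetrahedra correspond to the orbits of $C'$-maximal rectangles. In the universal cover of $Y\setminus C'$, the ideal vertices of a tetrahedron are the vertices of the corresponding lifted rectangle.
- The orderings $(W,S,N,E)$ orient the tetrahedra coherently.
- Suppose two points of $\widetilde C'$ are opposite corners of a rectangle containing no other point of $\widetilde C'$. Then they are the vertices $S,N$ of exactly one $C'$-maximal rectangle.
- The edges of angle $\pi$ are $WE$ and $SN$, and edges are coloured by the sign of their slope. Thus $\mathcal V$ has $h(C')$ hinge tetrahedra.

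**(V3)** Every finite transverse veering triangulation of an oriented manifold arises as in (V2) from a flow on a Dehn filling [AT, Theorem 5.1; Ts2, Chapter 2].

Theorem B follows from Theorem 2.1 and (V3). If necessary, one first passes to a finite cover that is oriented and transverse.

### The branched cover

Put $M=Y\setminus C$ and $\Gamma=\pi_1M$, and fix $C'$ as in (V1). Let $P$ be the universal cover of $\mathcal O\setminus\widetilde C$. It is the orbit space of the flow on $\widetilde M$, and it is an oriented plane with two nonsingular foliations preserved by $\Gamma$.

Complete $P$ to a branched cover $\widehat P\to\mathcal O$ by adding branch points of infinite order over $\widetilde C$. We call these points *cusps*. Let $X\subset\widehat P$ be the preimage of $\widetilde C'$.

From now until the end of §3, "leaf" means a leaf of $P$. The closure $\bar\lambda\subset\widehat P$ of a leaf projects injectively into a leaf of $\mathcal O$, so it contains at most one point of $X$. In particular, at most one end of $\lambda$ is a cusp. The set $\widehat P\setminus\bar\lambda$ has two components, the *sides* of $\lambda$.

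Two horizontal segments joining the same two vertical leaves are equal or disjoint. By planarity we obtain:

**(O)** Such segments meet the two leaves in the same order, when the leaves are oriented in parallel.

A rectangle whose interior misses $\widetilde C$ lifts to $\widehat P$, and the deck group permutes its lifts simply transitively. For a lifted $C'$-maximal rectangle $\sigma$, let $[\sigma]\in X^4$ be its tuple of vertices $(W,S,N,E)$. Rotating the coordinates by $\pi$ changes this tuple by an even permutation.

**Lemma 2.2.** *Let $\Phi:X^4\to\mathbb R$ be a bounded, alternating, $\Gamma$-invariant cocycle. Then*
$$\Big|\sum_{\sigma\bmod\Gamma}\Phi([\sigma])\Big|\le\|\Phi\|_\infty\,\|M\| .$$

*Proof.* The compact exterior $\overline M$ of $C$ consists of the truncated tetrahedra of $\mathcal V$ and solid tori around $C'\setminus C$. In its universal cover, the boundary planes and the lifted solid tori correspond to the points of $X$.

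Choose an equivariant function $f$ from this cover to $X$, not required to be continuous, as follows. It sends each boundary plane or lifted solid torus to the corresponding point. It sends every other point to an ideal vertex of the open simplex containing it. This is possible because $\Gamma$ acts freely on the cover.

Apply $f$ to the vertices of a lifted singular 3-simplex and then apply $\Phi$. This defines a singular cocycle on $\overline M$ of norm at most $\|\Phi\|_\infty$. It vanishes on simplices in $\partial\overline M$ and on simplices in a solid torus.

Evaluate this cocycle on a relative fundamental cycle subdividing the given decomposition. By the signed form of Sperner's lemma, the truncated tetrahedron corresponding to $\sigma$ contributes $\Phi([\sigma])$, up to one global sign. The inequality follows from the definition of $\|M\|$. ∎

## 3. A bounded cocycle that counts hinges

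A *framed hinge* is a lift $Q\subset\widehat P$ of a hinge for $C$, together with a choice of which vertical side is west. Its four vertices are cusps. The group $\Gamma$ acts freely on framed hinges, with $2h(C)$ orbits.

Take coordinates on $Q$ with $x(W)=0$ and $x(E)=1$. Put
$$\varepsilon(Q)=\operatorname{sign}\big(y(E)-y(W)\big),\qquad t_0=\min\{x(S),x(N)\}.$$
Let $R\subset Q$ be the rectangle with opposite corners $W$ and $E$. For $0\le t\le1$, let $\lambda_t$ be the vertical leaf containing the interior of the segment $\{x=t\}$ of $R$. The closures $\bar\lambda_t$ are pairwise disjoint, since they project into distinct leaves of $\mathcal O$. Each $\lambda_t$ has a west side and an east side.

We will use the following observation:

**(R)** Every horizontal segment in $P$ from $\lambda_0$ to $\lambda_1$ lies in $R$.

To see this, suppose $\varepsilon(Q)=1$; the other case is a reflection. Then $\lambda_0$ has $W$ as its south end and $\lambda_1$ has $E$ as its north end. A segment not in $R$ would meet $\lambda_0$ north of the horizontal midline of $R$, and would meet $\lambda_1$ south of it. This contradicts (O).

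Define a colouring $\kappa_Q:X\to\{0,1,2,3\}$ by these rules:

- $\kappa_Q(p)=0$ if $p$ is west of $\lambda_0$.
- $\kappa_Q(p)=3$ if $p$ is east of $\lambda_1$.
- $\kappa_Q(p)=2$ if $p$ is east of some $\lambda_t$ with $t>t_0$, but not east of $\lambda_1$.
- $\kappa_Q(p)=1$ otherwise.

A point of $X\cap\bar\lambda_t$ has colour $1$ if $t\le t_0$ and colour $2$ if $t>t_0$.

Let $\varphi_Q(p_0,p_1,p_2,p_3)$ be the sign of the permutation $i\mapsto\kappa_Q(p_i)$ if the four colours are distinct, and $0$ otherwise. This is the pullback of an alternating 3-cochain on a four-point set. Such a set has no nonzero alternating 4-cochains, so $\varphi_Q$ is a cocycle.

**Lemma 3.1 (degree).** *Only finitely many lifted $C'$-maximal rectangles $\sigma$ have $\varphi_Q([\sigma])\neq0$, and*
$$\sum_\sigma\varphi_Q([\sigma])=\varepsilon(Q).$$

*Proof.* The points of $X\cap R$ are finite in number and have distinct heights. List them from south to north as $p_0,\dots,p_m$. Thus $\{p_0,p_m\}=\{W,E\}$.

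Suppose the vertices of $\sigma$ have four different colours. Colours $0$ and $3$ both occur, so the interior of $\sigma$ meets every $\lambda_t$. Choose coordinates on $\sigma$ with $x=t$ on $\lambda_t$. Its west vertex then has colour $0$ and its east vertex has colour $3$. Its south and north vertices therefore have abscissae in $[0,1]$.

By (R), the part $\{0\le x\le1\}$ of $\sigma$ lies in $R$. Since the interior of $\sigma$ misses $X$, its south and north vertices are $p_{i-1}$ and $p_i$ for some $i$.

Conversely, by (V2), each pair $p_{i-1},p_i$ gives the south and north vertices of exactly one rectangle $\sigma_i$. No point of $X\cap R$ lies strictly between their heights, so $\sigma_i$ extends beyond both $\lambda_0$ and $\lambda_1$. Its vertices have colours $(0,\kappa_Q(p_{i-1}),\kappa_Q(p_i),3)$, where the middle two entries lie in $\{1,2\}$. Hence
$$\varphi_Q([\sigma_i])=\kappa_Q(p_i)-\kappa_Q(p_{i-1}).$$
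The sum telescopes. Since $\kappa_Q(W)=1$ and $\kappa_Q(E)=2$, it equals $\varepsilon(Q)$. ∎

The hinge condition enters in the next lemma.

**Lemma 3.2 (uniqueness).** *Let $Q,Q'$ be framed hinges with $\varepsilon(Q)=\varepsilon(Q')$. Suppose that $a,u,v,b\in X$ have colours $0,1,2,3$ respectively for both $\kappa_Q$ and $\kappa_{Q'}$. Then $Q=Q'$ as framed hinges.*

*Proof.* By reflection we may assume both signs are $+1$. The hinge condition then says
$$t_0=x(N)<x(S).$$
Write $\lambda_N=\lambda_{x(N)}$ and $\lambda_S=\lambda_{x(S)}$. Primes denote objects belonging to $Q'$.

The vertical leaves separating $a$ from $b$ are linearly ordered from $a$ towards $b$. Orient each of them so that $a$ is on its left. They include all the $\lambda_t$ and $\lambda'_t$, which are then oriented northwards. A separating leaf between $\lambda_0$ and $\lambda_1$ must cross $R$, so it is one of the $\lambda_t$. The same holds for $Q'$.

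*Step 1: $\lambda_0'<\lambda_N<\lambda_1'$.* For all $t>t_0$ close enough to $t_0$, the point $u$ is west of $\lambda_t$ and $v$ is east of $\lambda_t$. Since $u$ is not west of $\lambda_0'$ and $v$ is not east of $\lambda_1'$, we get $\lambda_0'<\lambda_t<\lambda_1'$. Hence $\lambda_0'\le\lambda_N<\lambda_1'$. Equality is impossible, because $\lambda_N$ has a cusp at its north end and $\lambda_0'$ has a cusp at its south end.

*Step 2: $\lambda_1'\ge\lambda_1$.* Otherwise $\lambda_1'=\lambda_t$ with $x(N)<t<1$. This leaf passes through the north side of $Q$ and continues beyond it, up to its north end $E'$.

By Step 1, $R'$ crosses $\lambda_N$. So near the top of $R'$ there is a horizontal segment $\alpha$ from $\lambda_N$ to $\lambda_t$ that meets $\lambda_t$ north of $Q$.

The leaf $\lambda_N$ ends at $N$, on the north side of $Q$. So a horizontal segment of $Q$ close enough to that side meets $\lambda_N$ north of $\alpha$. It meets $\lambda_t$ south of $\alpha$. This contradicts (O).

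*Step 3: $\lambda_0'\le\lambda_0$.* Since $x(N)<x(S)$, Steps 1 and 2 give $\lambda_0'<\lambda_S<\lambda_1'$. Now apply the argument of Step 2 rotated by $\pi$, with $S$ in place of $N$ and $W'$ in place of $E'$.

Exchanging $Q$ and $Q'$ gives the opposite inequalities. Thus $\lambda_0=\lambda_0'$ and $\lambda_1=\lambda_1'$, and $R=R'$ by (R). Finally, $Q$ is recovered from $R$ by extending north and south as far as the first cusps. ∎

*Proof of Theorem 2.1.* Define
$$\Phi=\sum_Q\varepsilon(Q)\,\varphi_Q,$$
where the sum is over all framed hinges.

Fix four distinct points of $X$. If $\kappa_Q$ gives them distinct colours, then some $\lambda_t$ separates the points of colours $0,1$ from the points of colours $2,3$. Vertical leaves do not cross, so all such $Q$ give the same partition of the four points into two pairs.

Exactly eight colourings are compatible with this partition. By Lemma 3.2, each of them comes from at most one $Q$ of each sign, and the two signs contribute oppositely. So the sum defining $\Phi$ is pointwise finite, and $\|\Phi\|_\infty\le8$.

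Thus $\Phi$ is a bounded, alternating, $\Gamma$-invariant cocycle. The group acts freely on both the rectangles $\sigma$ and the framed hinges $Q$. Summing over orbits of pairs $(Q,\sigma)$ in two ways and using Lemma 3.1, we get
$$\sum_{\sigma\bmod\Gamma}\Phi([\sigma])=\sum_{Q\bmod\Gamma}\varepsilon(Q)\sum_\sigma\varphi_Q([\sigma])=2h(C).$$
Lemma 2.2 gives $2h(C)\le8\|M\|$. ∎

## 4. From packets to hinges

From now on $G<\mathrm{PSL}_2(\mathbb R)$ is a lattice, $\Sigma=G\backslash\mathbb H^2$, and $Y=T^1\Sigma=G\backslash\mathrm{PSL}_2(\mathbb R)$.

Record an oriented geodesic of $\mathbb H^2$ by its backward and forward endpoints $(x,y)$. Both coordinates increase in the positive direction of the circle $\partial\mathbb H^2$. A *box* is a product $I\times J$ of disjoint closed arcs.

Given a finite set $C$ of closed orbits, call their lifts *marked points*. A box contains finitely many marked points. No two marked points have the same $x$ or the same $y$. Define hinges among boxes as in §2, and let $h(C)$ now be the number of $G$-orbits of hinge boxes. The action on boxes is free.

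**Proposition 4.1.** *For every lattice $G$, $\ \mathrm{Vol}(Y\setminus C)\ge v_3h(C)/4$.*

*Proof.* If $G$ is cocompact, the geodesic flow is a transitive Anosov flow. Its orbit space is the universal cover of the space of oriented geodesics. Inequivalent hinge boxes lift to inequivalent hinges, so Theorem 2.1 applies.

Suppose that $\Sigma$ has cusps. Both sides are multiplicative in finite covers, so we may assume $\Sigma$ is a surface. Deform the metric to open the cusps into funnels, and let $\Sigma_0$ be the convex core. The orbits in $C$ move by an isotopy, and the cyclic order of the endpoints of their lifts is unchanged.

Let $D$ be the double of $\Sigma_0$, with $C$ lying in one half. Then $T^1D\setminus C$ is obtained from $Y\setminus C$ by attaching a circle bundle along tori. Hence $\|T^1D\setminus C\|\le\|Y\setminus C\|$.

A hinge for $\Sigma$ gives four geodesics in a fixed copy $\widetilde\Sigma_0\subset\widetilde D$. They lie on the sides of a box $I\times J$ in the same pattern. No marked geodesic of this copy lies in the interior of the box.

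A marked geodesic of any other copy has both endpoints in a single complementary interval of the limit set of $\widetilde\Sigma_0$. Such an interval cannot meet both $I$ and $J$, because their endpoints lie in the limit set. So the box is a hinge for $D$.

An element of $\pi_1D$ relating two of these hinges preserves $\widetilde\Sigma_0$, so inequivalent hinges stay inequivalent. Now apply the cocompact case to $D$. ∎

An *anchored hinge* is a hinge with one of $W,E$ chosen as its *anchor*. Its *partner* is whichever of $S,N$ is farther from the anchor in the $x$ direction. There are $2h(C)$ orbits of anchored hinges.

Two marked points of a box *see* each other if the sub-box they span contains no other marked point.

**Lemma 4.2.** *Let $E$ be a marked point on the east side of a box. Let $z_1,z_2,z_3$ be marked points of the box with $x(z_1)<x(z_2)<x(z_3)<x(E)$. Suppose that $z_1$ and $z_2$ see $E$. Suppose also that $z_1,z_3$ lie below $E$ and $z_2$ lies above it, or the reverse.*

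*Then there is a hinge anchored at $E$ whose partner has abscissa in $[x(z_1),x(z_2)]$ and height between $y(E)$ and $y(z_2)$.*

*Proof.* Say $z_2$ is above $E$; the other case is symmetric. List from east to west the marked points of the box that see $E$. On either side of $E$, above or below, later entries are closer to $E$ in height.

The sub-box spanned by $E$ and any other marked point contains an entry of the list. Applying this to $z_3$, we see that some entry below $E$ precedes $z_2$.

Between $z_2$ and $z_1$ inclusive, choose an entry $N$ above $E$ that is immediately followed by an entry $W$ below $E$. Let $S$ be the last entry below $E$ that precedes $N$. Then
$$x(W)<x(N)<x(S)<x(E),\qquad y(S)<y(W)<y(E)<y(N).$$

Suppose the interior of $[x(W),x(E)]\times[y(S),y(N)]$ contained a marked point. Then it would contain an entry of the list. That entry would either be above $E$ and come between $N$ and $W$, or be below $E$ and come between $S$ and $W$. Both are impossible. So this box is a hinge, and the partner $N$ lies in the stated range. ∎

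A *divided box* is a box cut by a vertical segment into a western and an eastern part. List its marked points by height. A *run* is a maximal block of consecutive points lying in the same part. Runs are the general form of the packets of [BK].

A divided box *splits* an anchored hinge if it contains the anchor in one part and the partner in the other.

**Lemma 4.3.** *Suppose a divided box has $j$ quadruples of consecutive runs of type west, east, west, east. Then it splits at least $j$ anchored hinges.*

*Proof.* In such a quadruple, take from each run the point closest to the dividing segment. Call these points $q_1,q_2,q_3,q_4$, from south to north. Each $q_i$ sees $q_{i+1}$.

We find a split hinge anchored at $q_2$ or $q_3$. This suffices, since different quadruples have disjoint middle pairs.

*Case 1: $x(q_1)<x(q_3)$.* The endpoints $x(q_1),x(q_2),y(q_1),y(q_2)$ occur in this cyclic order. Let $g\in G$ be a hyperbolic element with axis $q_2$ and attracting fixed point $x(q_2)$. As $n\to\infty$, the two endpoints of $z=g^nq_1$ converge to $x(q_2)$ from opposite sides.

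For large $n$, therefore, $x(q_3)<x(z)<x(q_2)$, and $y(z)$ lies between $x(q_2)$ and $y(q_1)$. So
$$[x(q_1),x(q_2)]\times[y(z),y(q_3)]$$
is a box, and in it $z$ lies below $q_2$. Apply Lemma 4.2 with $E=q_2$ and $(z_1,z_2,z_3)=(q_1,q_3,z)$. The partner lies in the western part of the original box.

*Case 2: $x(q_2)<x(q_4)$.* Reverse the orientation of the circle. This reverses both coordinates and reduces to Case 1 for the points $q_4,q_3,q_2$. The anchor is $q_3$.

*Case 3: $x(q_3)<x(q_1)$ and $x(q_4)<x(q_2)$.* Apply Lemma 4.2 to the part of the original box west of $q_2$, with $E=q_2$ and $(z_1,z_2,z_3)=(q_3,q_1,q_4)$. Again the partner lies in the western part. ∎

*Proof of Theorem E.* Let $\mathsf L(z)=z/(z+1)$ and $\mathsf R(z)=z+1$. The marked points in $(-\infty,0)\times(0,\infty)$ are the axes of the cyclic rotations $w$ of the code words of $C$. Their order by $y$ is the lexicographic order of the words $w^\infty$. This is their order on the branch line of the Lorenz template [BW, Gh].

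The strand ending at $w$ is overcrossing exactly when the last letter of $w$ is $\mathsf L$. This happens exactly when $x\in(-1,0)$. Enclose all these marked points in a box and divide it at $x=-1$.

Two consecutive overcrossing strands are parallel exactly when their endpoints are adjacent. So the $k$ packets are the eastern runs. Overcrossing strands move right and undercrossing strands move left, so the first run is western and the last is eastern. By Lemma 4.3, the box splits at least $k-1$ anchored hinges.

For each of these hinges, the anchor and the partner enter the Farey triangle $(-1,0,\infty)$ through different sides. So $(0,\infty)$ is the first Farey edge that both cross. An element of $\mathrm{PSL}_2(\mathbb Z)$ relating two of these anchored hinges must preserve this edge and its co-orientation, and is therefore trivial.

Thus $2h(C)\ge k-1$, and Proposition 4.1 finishes the proof. ∎

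For example, in a de Bruijn word of length $n=2^m$, every word of length $m-1$ is preceded by both letters. This gives at least $n/2$ changes of run, so $k\ge n/4$.

## 5. Volume from the measure of a neighbourhood

*Proof of Theorem C.* The group $\mathrm{PSL}_2(\mathbb R)$ acts simply transitively on triples $(\xi,\xi',\eta)$ of distinct boundary points with a given cyclic order. Normalise Haar measure so that it corresponds to
$$\frac{d\xi\,d\xi'\,d\eta}{|\xi-\xi'|\,|\xi-\eta|\,|\xi'-\eta|}.$$
Let $V$ be the total measure of $Y$. It is a fixed multiple of $\mathrm{Area}(\Sigma)$. Write $h=h(C)$.

*Step 1: the mean number of runs.* Let $B=[0,2]\times[3,4]$, divided at $x=1$. Let $n(g)$ be the number of runs in $gB$. This is a function on $Y$. By Lemma 4.3, $gB$ splits at least $(n(g)-4)/2$ anchored hinges.

Fix an anchored hinge, with anchor $(x,y)$ and partner $(x',y')$. Parametrise $g$ by the triple $g^{-1}(x,x',y)$. If $gB$ splits the hinge, the third coordinate lies in $[3,4]$. The first two lie in $[0,1]$ and $[1,2]$, in an order fixed by the cyclic order of the triple. So the set of such $g$ has measure at most
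$$\int_0^1\!\!\int_1^2\frac{d\xi'\,d\xi}{\xi'-\xi}=2\log2<2 .$$
Unfolding over the $2h$ orbits of anchored hinges gives
$$\int_Yn\,d\mu\le4+8h/V.\tag{2}$$

*Step 2: a doubling inequality.* The *size* of a box is its measure with respect to $dx\,dy/(x-y)^2$. The size determines the cross-ratio of the four endpoints, so $\mathrm{PSL}_2(\mathbb R)$ is transitive on boxes of a given size. Hence
$$F(s)=\mu\{Gg: gB_s\text{ contains a marked point}\}$$
does not depend on the choice of a box $B_s$ of size $s$.

Let $s\le1/16$. In $B$ take at least $1/(32s)$ horizontal strips of height $16s$ with disjoint interiors. Since $|x-y|\le4$ on $B$, each half of each strip has size at least $s$. So each strip contains two boxes of size $s$, adjacent along the dividing segment, whose union is a box of size $2s$.

The probability that the $g$-translates of both boxes contain marked points is $2F(s)-F(2s)$. Almost surely, each strip where this happens gives a different change of run. By (2),
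$$\frac{F(s)}{s}-\frac{F(2s)}{2s}\le64+\frac{128h}{V}.\tag{3}$$
This also holds for $s>1/16$, since $F\le1$.

*Step 3: summing over scales.* For small $r$, the vectors within distance $r$ of a fixed base vector are tangent to geodesics in a box of size $s=c_0r^2$, where $c_0$ is absolute. Therefore $F(s)\ge\mu(\mathcal N_r(C))\ge\theta$.

Put $m=\lceil\log_2(2/\theta)\rceil$, and add the inequalities (3) at the scales $s,2s,\dots,2^{m-1}s$. We get
$$\frac{\theta}{2s}\le\frac{F(s)}s-\frac{F(2^ms)}{2^ms}\le m\Big(64+\frac{128h}V\Big).$$
Hence
$$\frac hV\ge\frac{\theta}{256\,c_0r^2\log_2(4/\theta)}-\frac12 ,$$
and Proposition 4.1 completes the proof. ∎

*Proof of Corollary D.* Let $\mu_d$ be the normalised length measure on $C_d$, and put $r=d^{-1/4}$. We use three facts from [ELMV].

- The length satisfies $\ell(C_d)=d^{1/2+o(1)}$.
- By Duke's theorem, there is a compact $K\subset Y$ with $\mu_d(K)\ge1/2$ for all large $d$.
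- By Linnik's basic lemma [ELMV, Proposition 3.6], for every $\epsilon>0$,
$$(\mu_d\times\mu_d)\{(z,z')\in K^2:\operatorname{dist}(z,z')\le2r\}\ll_{K,\epsilon}r^3d^\epsilon .$$

Let $f(w)$ be the $\mu_d$-measure of the part of $K$ within distance $r$ of $w$. Then $\int f\,d\mu\gg r^3$ and $\int f^2d\mu\ll r^6d^\epsilon$. The function $f$ vanishes outside $\mathcal N_r(C_d)$, so Cauchy–Schwarz gives $\mu(\mathcal N_r(C_d))\gg d^{-\epsilon}$.

Theorem C now gives volume $\gg d^{1/2-\epsilon}/\log d$. The upper bound is (1). ∎

## 6. Proof of Theorem A

It remains to show that a generic geodesic has a large neighbourhood at the scale $r\asymp\ell^{-1/2}$.

The flow is $v\mapsto va_t$, where $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. Let $u_x$ and $n_y$ be the lower and upper unipotent matrices with off-diagonal entries $x$ and $y$. Then
$$u_xa_t=a_tu_{xe^t},\qquad n_ya_t=a_tn_{ye^{-t}}.$$
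In the coordinates $a_tu_xn_y$, Haar measure is a constant multiple of $dt\,dx\,dy$.

We use ergodicity of the flow and three further standard facts.

**(D1) Expanding horocycles.** There is $\delta>0$ such that, for compact $K\subset Y$, $z\in K$, $t\ge0$ and bounded Lipschitz $\psi$,
$$\int_0^1\psi(zu_xa_t)\,dx=\int\psi\,d\mu+O_K\big(e^{-\delta t}(\|\psi\|_\infty+\operatorname{Lip}\psi)\big).$$
This is the usual consequence of exponential mixing, obtained by thickening the arc and smoothing $\psi$; see [KM, §2.4].

**(D2) Closing lemma.** Fix $\eta>0$. Suppose $\rho$ is small, $\tau\ge\eta$, and $\operatorname{dist}(w,wa_\tau)\le\rho$. Then $w=zu_xn_y$, where $z$ has a period $p=\tau+O(\rho)$, not necessarily minimal, and $|x|=O(\rho e^{-p})$, $|y|=O(\rho)$. The constants depend only on $\eta$. This follows by locating the fixed points of $a_\tau b$ for $b$ near the identity, so compactness of $Y$ is not needed.

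**(D3) Closed orbits.** The number of primitive closed orbits of length at most $L$ is asymptotic to $e^L/L$. The average of their normalised length measures converges to $\mu$ [Ro, Chapter 5].

For large $L$, put
$$r=r(L)=(\beta V/L)^{1/2},\qquad\Lambda=(\log L)^2 .$$
The $4r$-neighbourhood of an orbit segment of length at most $L$ is covered by $L/r+1$ balls of radius $5r$. Its $\mu$-measure is therefore at most an absolute constant times $Lr^2/V=\beta$. Fix the absolute constant $\beta>0$ so that this measure is at most $1/10$.

Write $v[t_1,t_2]=\{va_t:t_1\le t\le t_2\}$.

**Lemma 6.1.** *There is an absolute constant $\theta_0>0$ such that the set*
$$\mathcal E_L=\{v\in Y:\mu(\mathcal N_r(v[\Lambda,L-\Lambda]))<\theta_0\}$$
*satisfies $\mu(\mathcal E_L)\to0$ as $L\to\infty$.*

*Proof.* Choose $v$ at random with law $\mu$. We show that for at least half the time the orbit is not close to its own past.

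*Long returns.* For $\Lambda\le t\le L$, define
$$\psi_{v,t}(w)=\max\Big\{0,\min\Big\{1,\,4-\frac{\operatorname{dist}(w,v[0,t-\Lambda])}r\Big\}\Big\},$$
$$D_t(v)=\psi_{v,t}(va_t)-\int\psi_{v,t}\,d\mu .$$
The function $\psi_{v,t}$ is $r^{-1}$-Lipschitz and has integral at most $1/10$. Also $|D_t|\le1$.

We claim that $\int D_tD_{t'}\,d\mu\to0$, uniformly over $t'\ge t+\Lambda$. Put $\tau=t'-\Lambda/2$ and $v_x=vu_{xe^{-\tau}}$ for $0\le x\le1$. Up to time $t'-\Lambda$, the orbits of $v$ and $v_x$ are $O(e^{-\Lambda/2})$ apart. Since $e^{-\Lambda/2}/r\to0$, we have uniformly
$$D_t(v_x)=D_t(v)+o(1),\qquad\|\psi_{v_x,t'}-\psi_{v,t'}\|_\infty=o(1).$$
On the other hand, $v_xa_{t'}=(va_\tau)u_xa_{\Lambda/2}$. If $va_\tau$ lies in a fixed compact set $K$, then (D1) applied to $\psi_{v,t'}$ gives
$$\int_0^1D_{t'}(v_x)\,dx=O_K(e^{-\delta\Lambda/2}/r)+o(1)=o(1).$$
Each map $v\mapsto v_x$ preserves $\mu$. Averaging over $x$ therefore gives
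$$\Big|\int D_tD_{t'}\,d\mu\Big|\le\mu(Y\setminus K)+o(1).$$
As $K$ is arbitrary, the claim follows.

Consequently $L^{-1}\int_\Lambda^LD_t\,dt\to0$ in $L^2(\mu)$. So, with probability tending to $1$, the times $t$ at which $va_t$ is within $3r$ of $v[0,t-\Lambda]$ have total measure at most $L/5$.

*Short returns.* Fix a compact set $K_0$ with $\mu(K_0)>9/10$. Choose $\eta>0$ so that $\mathrm{PSL}_2(\mathbb R)\to Y$ is isometric on the $\eta$-balls centred over $K_0$.

Consider the set of $w$ with $\operatorname{dist}(w,wa_{-\tau})\le3r$ for some $\tau\in[\eta,\Lambda]$. By (D2) with time reversed, and by (D3), its measure is
$$O\Big(\sum_{p\le\Lambda+1}p\,r^2e^{-p}\Big)=O(r^2\Lambda^2)=o(1).$$
The sum runs over closed orbits and their multiples, of period $p$. By Markov's inequality, with probability tending to $1$, the orbit of $v$ spends time $o(L)$ in this set.

*Conclusion.* By ergodicity, with probability tending to $1$, the orbit spends time at most $L/5$ outside $K_0$. Remove the three kinds of exceptional times from $[\Lambda,L-\Lambda]$. The remaining set has measure at least $L/2$, so it contains at least $L/(12r)$ times that are $3r$-separated.

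The corresponding points lie in $K_0$ and are pairwise at least $3r$ apart. For time differences of at least $\eta$, this holds because we removed the returns. For smaller differences it holds by the choice of $\eta$.

The $r$-balls about these points are disjoint and embedded. Their total measure is at least an absolute constant times $(L/r)(r^3/V)=\beta$. ∎

Now let $L$ be a large integer. Call a primitive closed orbit $\gamma$ with $\ell(\gamma)\in(L,L+1]$ *thin* if $\mu(\mathcal N_{2r(L)}(\gamma))<\theta_0$.

**Lemma 6.2.** *Thin orbits have density zero.*

*Proof.* Fix a compact set $K$. Consider the points $v=zu_xn_y$, where $z\in\gamma\cap K$ for a thin orbit $\gamma$ with length in $(L,L+1]$, and where $|x|\le e^{-L}$ and $|y|\le1$.

For $t\in[\Lambda,L-\Lambda]$, the distance from $va_t$ to $za_t$ is $O(e^{-\Lambda})$, which is less than $r$. Hence $v\in\mathcal E_L$.

The map $(\gamma,z,x,y)\mapsto v$ has multiplicity $O_K(1)$. To see this, fix a lift $g\in\mathrm{PSL}_2(\mathbb R)$ of $v$. A preimage gives the lift $\tilde z=g(u_xn_y)^{-1}$ of $z$, and an element $T\in G$ with $T\tilde z=\tilde za_{\ell(\gamma)}$. The oriented axis of $T$ determines $x$ and $y$, and hence the preimage. Moreover $\operatorname{dist}(Tg,ga_L)=O(1)$. Since $v$ is within a bounded distance of $K$, only $O_K(1)$ elements $T$ satisfy this.

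Computing the measure in the coordinates $a_tu_xn_y$ gives
$$e^{-L}\sum_{\substack{\gamma\text{ thin}\\ L<\ell(\gamma)\le L+1}}\ell(\gamma\cap K)\ \ll_K\ \mu(\mathcal E_L)=o(1).$$
Sum over the unit intervals of lengths. It follows that only $o(e^L/L)$ thin orbits of length at most $L$ spend at least half their time in $K$.

By (D3), the orbits that spend less than half their time in $K$ have upper density at most $2\mu(Y\setminus\operatorname{int}K)$. This can be made arbitrarily small by enlarging $K$. ∎

Suppose that $\gamma$ is not thin and that $\ell(\gamma)\in(L,L+1]$. Theorem C, with radius $2r(L)$, gives
$$\mathrm{Vol}(Y\setminus\gamma)\ \ge\ \frac{c_1\theta_0\,\mathrm{Area}(\Sigma)}{4\beta V\log(4/\theta_0)}\,L-c_2\,\mathrm{Area}(\Sigma).$$
The coefficient of $L$ is an absolute positive constant. Together with Lemma 6.2, this proves Theorem A. ∎
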